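# The low Mach number limit with no-slip walls and ill-prepared data: strong solutions for as long as the incompressible flow is regular

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the barotropic compressible Navier–Stokes equations at small Mach number $\varepsilon$, in an arbitrary smooth bounded domain, with the no-slip condition and large ill-prepared data. We prove that the strong solution exists, with uniform bounds, on every finite or infinite time interval on which the incompressible solution stays bounded in $L^4$. In two dimensions it is therefore global for data of any size, once $\varepsilon$ is small. The solenoidal part of the velocity converges in $L^\infty_tL^4_x$ at the rate $\varepsilon^{1/8}$, and this rate is optimal in every domain.

## 1. The problem and the results

Let $\Omega\subset\mathbb R^d$, $d\in\{2,3\}$, be a smooth bounded domain. We study
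$$
\rho_t+\operatorname{div}(\rho u)=0,\qquad \rho(u_t+u\cdot\nabla u)+\varepsilon^{-2}\nabla P(\rho)=Lu,\qquad u|_{\partial\Omega}=0. \tag{1.1}
$$
Here $L=\mu\Delta+(\mu+\lambda)\nabla\operatorname{div}$, with fixed $\mu>0$ and $2\mu+d\lambda\ge0$. The pressure is smooth on $(0,\infty)$, with $P'>0$ and $P'(1)=1$. Put
$$q=\varepsilon^{-1}\big(P(\rho)-P(1)\big).$$
The data are *ill-prepared* when $\nabla q_0$ and $\operatorname{div}u_0$ are merely bounded as $\varepsilon\to0$.

Let $\mathbb P$ be the Leray projection and $\mathbb Q=I-\mathbb P$. The expected limit is
$$
v_t+\mathbb P(v\cdot\nabla v)=\mu\mathbb P\Delta v,\qquad \operatorname{div}v=0,\qquad v|_{\partial\Omega}=0,\qquad v(0)=\mathbb Pu_0. \tag{1.2}
$$

### Previous results

* **No boundary.** The theory goes back to Ebin and to Klainerman–Majda [KM]. In $\mathbb R^d$ and $\mathbb T^d$, Danchin [Da] showed for ill-prepared data that the lifespan of the incompressible flow controls that of the compressible one. Fujii [Fu] obtained global large solutions in critical spaces on $\mathbb R^d$.
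* **Weak solutions.** The limit is due to Lions–Masmoudi [LM] and, for no-slip walls, to Desjardins–Grenier–Lions–Masmoudi [DGLM]. These results do not give regularity or uniqueness.
* **No-slip walls, well-prepared data.** Uniform local existence of strong solutions is known, also for non-isentropic models. See Jiang–Ou [JO] and Gu–Jiang–Ju–Ou [GJJO].
* **Slip walls, ill-prepared data.** Uniform local existence is due to Masmoudi–Rousset–Sun [MRS] and Ou–Yang [OY]. Ou–Wang [OW] include gravity.
* **No-slip walls, ill-prepared data.** Masmoudi–Sun–Wang–Zhang [MSWZ] point out that, because of the strong boundary layers, this case "is more subtle and has not been addressed". They prove uniform short-time existence in a flat periodic strip. They assume a small-divisor condition on its dimensions and a vertical viscosity $\varepsilon^\kappa$, $0<\kappa<3$. That vanishing-viscosity regime is different from (1.1).

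To my knowledge, even an $\varepsilon$-independent existence time for strong solutions of (1.1) with ill-prepared data was open in a general bounded domain. We prove this, together with the global statement.

### New results

Write $\|\cdot\|_p$ for the $L^p(\Omega)$ norm, $\|\cdot\|=\|\cdot\|_2$, and $\langle\cdot,\cdot\rangle$ for the $L^2$ pairing. Define
$$
N(q,u)=\|q\|_{H^1}+\|u\|_4+\|\operatorname{div}u\|+\varepsilon\|(q,u)\|_{H^2}.
$$
We say the data have *size at most $M$* if $\rho_0\in H^2$ is positive with mean $1$, $u_0\in H^2\cap H^1_0$, and $N(q_0,u_0)\le M$. This covers $\rho_0=1+\varepsilon\sigma_0$ with $\int\sigma_0=0$ and $(\sigma_0,u_0)$ in any bounded subset of $H^2\times(H^2\cap H_0^1)$. Strong solutions are those in the class (F1) of Section 2.

**Theorem 1.** For every $M\ge1$ there are $\varepsilon_0,C_M>0$, depending only on $M,\Omega,\mu,\lambda,P$, with the following property. Let $0<\varepsilon\le\varepsilon_0$ and $0<T\le\infty$. Suppose the data have size at most $M$, and the mild solution $v\in C([0,T);L^4)$ of (1.2) satisfies $\sup_{t<T}\|v(t)\|_4\le M$.

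Then (1.1) has a unique strong solution on $[0,T)$, and
$$
\sup_{t<T}N(q,u)^2+\int_0^T\big(\|u\|_{H^1}^2+\|q\|_{H^2}^2+\varepsilon^2\|u\|_{H^3}^2\big)\,dt\le C_M,
$$
$$
\sup_{t<T}\|\mathbb Pu-v\|_4\le C_M\varepsilon^{1/8},\qquad \sup_{t<T}\|\rho-1\|_\infty\le C_M\varepsilon^{1/2}.
$$
The acoustic part tends to zero weakly: $\|\int_J\mathbb Qu\,dt\|_{H^1}\le C_M\varepsilon^{1/4}$ for every interval $J\subset[0,T)$ of length at most $1$.

**Corollary 2.** For data of size at most $M$ and $\varepsilon$ small in terms of $M$, the lifespan $T_\varepsilon$ of the strong solution satisfies:

1. $T_\varepsilon\ge T_0(M)>0$.
2. If $d=2$, then $T_\varepsilon=\infty$.
3. If $d=3$ and $\|\mathbb Pu_0\|_4\le\eta(\Omega,\mu)$, then $T_\varepsilon=\infty$. The acoustic data $(q_0,\mathbb Qu_0)$ may be large.

Moreover, fix $(\sigma_0,u_0)$ as above and let $T^*$ be the lifespan of $v$. Then $\liminf_{\varepsilon\to0}T_\varepsilon\ge T^*$. If $T^*=\infty$, then $T_\varepsilon=\infty$ for all small $\varepsilon$.

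**Theorem 3 (sharpness).** In every $\Omega$ there are smooth data $\rho_0=1+\varepsilon\psi$, $u_0=0$, for which $\sup_t\|\mathbb Pu-v\|_4\ge c\,\varepsilon^{1/8}$ for all small $\varepsilon$, and $\sup_t\|u\|_{H^1}\to\infty$ as $\varepsilon\to0$.

### Method

Our scheme resembles the one that Liu and Titi [LT] used for the compressible primitive equations. It has three ingredients.

1. *Differentiate along directions that commute with the singular operator, in a weighted energy where the $1/\varepsilon$ terms cancel.* In [LT] these are the horizontal directions. Here the direction is time, and we estimate $W=\varepsilon\partial_t(q,u)$, as in [Sc, MRS].
2. *Recover the rest from an equation that does not contain the singular pressure.* In [LT] this is the equation for the vertical derivative. Here it is the Leray-projected equation, treated by duality as for very weak solutions [FGS]. No boundary layer has to be constructed.
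3. *Use that the acoustic waves are two-dimensional.* In [LT] this is literally true. Our substitute is Lemma 8: a three-dimensional acoustic wave that satisfies the no-slip condition obeys, on time average, the two-dimensional Ladyzhenskaya inequality. This makes the estimate global.

Lemma 8 builds on the observation of [DGLM] that only waves with locally constant boundary pressure escape boundary damping. On the torus, the analogous role is played by the collinearity of resonances [Ma, Da].

## 2. Standard facts

We use Sobolev, trace and Gagliardo–Nirenberg inequalities with their three-dimensional exponents. They also hold for $d=2$, as one sees on $\Omega\times\mathbb T$. We fix an extension operator $E$ that is bounded from $H^j(\Omega)$ to $H^j(\mathbb R^d)$ for $j=0,1,2$.

**(F1) Local theory** ([Va]; the planar proof is the same). For fixed $\varepsilon$, positive $\rho_0\in H^2$ and $u_0\in H^2\cap H^1_0$, there is a unique local solution with $\rho>0$ and
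$$\rho\in C_tH^2\cap C^1_tH^1,\qquad u\in C_tH^2\cap L^2_tH^3,\qquad u_t\in C_tL^2\cap L^2_tH^1_0 .$$
It continues as long as $\|(\rho,u)\|_{H^2}+\|1/\rho\|_\infty$ stays bounded. In this class the energy identities below are justified by the Lions–Magenes lemma and Friedrichs' commutator lemma.

**(F2) Elliptic estimates** (see [Ga, MN]). For $j=0,1$, the map $L:H^{j+2}\cap H^1_0\to H^j$ is an isomorphism. For $U\in H^{j+2}\cap H^1_0$ and $p\in H^{j+1}$, the Stokes estimate gives
$$
\|U\|_{H^{j+2}}+\|\nabla p\|_{H^j}\le C\big(\|-LU+\nabla p\|_{H^j}+\|\operatorname{div}U\|_{H^{j+1}}\big). \tag{2.1}
$$
Let $Gg=\nabla\psi$, where $\Delta\psi=g-|\Omega|^{-1}\int g$ and $\partial_n\psi=0$. For $1<p<\infty$, the operators $G:L^p\to W^{1,p}$ and $\mathbb P:L^p\to L^p$ are bounded. For $u\in H^1_0$ we have $\mathbb Qu=G\operatorname{div}u$.

**(F3) Stokes semigroup** [Gi1]. Let $A=-\mu\mathbb P\Delta$ with Dirichlet conditions. The semigroup $e^{-tA}$ is analytic and exponentially stable on $L^p_\sigma$, $1<p<\infty$, and
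$$\|e^{-tA}\varphi_0\|_{W^{j,p}}\le Ct^{-j/2}e^{-ct}\|\varphi_0\|_p\qquad(j=0,1,2).$$
Put $|\varphi|_*=\|\varphi\|_{H^1}+\|\nabla\varphi\|_{L^{4/3}(\partial\Omega)}$. The Gagliardo–Nirenberg and trace inequalities give $|\varphi|_*\le C\|\varphi\|_{W^{1,4/3}}^{1/4}\|\varphi\|_{W^{2,4/3}}^{3/4}$. Hence, for some $c>0$,
$$
|e^{-tA}\varphi_0|_*+t\,|Ae^{-tA}\varphi_0|_*\le Ck(t)\|\varphi_0\|_{4/3},\qquad k(t)=t^{-7/8}e^{-ct}. \tag{2.2}
$$
Note that $k\in L^1\cap L^{10/9}(0,\infty)$. Green's formula and the trace embedding $H^1(\Omega)\to L^4(\partial\Omega)$ give
$$
|\langle g,\Delta\varphi\rangle|\le C\|g\|_{H^1}|\varphi|_* . \tag{2.3}
$$

**(F4) Mild solutions** [Gi2]. For data in $L^4_\sigma$, (1.2) has a unique mild solution in $C_tL^4_\sigma$. Its lifespan is bounded below in terms of $\|v(0)\|_4$, and it satisfies the energy equality. If $\|v\|_4\le M$ on $[0,T)$, then
$$\|v_t(t)\|_4\le C(M)(1+1/t).$$
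This is the usual analyticity estimate. It follows by running the contraction argument in a complex time sector of radius depending on $M$, and applying Cauchy's formula.

**(F5) Strichartz' inequality** [St]. $\ \|e^{i\tau|D|}f\|_{L^4(\mathbb R\times\mathbb R^3)}\le C\|f\|_{\dot H^{1/2}(\mathbb R^3)}$.

## 3. The continuity argument and first bounds

Let $\alpha=1/(\rho P'(\rho))$. Both $\alpha$ and $\rho$ are smooth functions of $\varepsilon q$, equal to $1$ at $0$. System (1.1) becomes
$$
\alpha(q_t+u\cdot\nabla q)+\varepsilon^{-1}\operatorname{div}u=0,\qquad \rho(u_t+u\cdot\nabla u)+\varepsilon^{-1}\nabla q=Lu. \tag{3.1}
$$
Set
$$
W=(a,b)=(\varepsilon q_t,\varepsilon u_t),\qquad w=\mathbb Pu,\qquad z=\mathbb Qu,
$$
$$
\mathcal D=\|u\|_{H^1}+\varepsilon\|u\|_{H^3}+\|q\|_{H^2}+\|W\|_{H^1},\qquad
\mathcal E(t)=\sup_{[0,t]}\big(N+\|W\|\big)+\|\mathcal D\|_{L^2(0,t)} .
$$
From now on, $C$ and $c$ depend only on $M,\Omega,\mu,\lambda,P$. Since $\varepsilon\|u\cdot\nabla(q,u)\|\le CN^2$, the equations give $\mathcal E(0)\le C$ for small $\varepsilon$.

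**Proposition 4.** Assume the hypotheses of Theorem 1 on the data and on $v$. There is a constant $C_0$ such that the following holds for every $K\ge1$ and all $\varepsilon\le\varepsilon_0(K)$. If the solution exists on $[0,T_1]\subset[0,T)$ and $\mathcal E(T_1)\le K$, then $\mathcal E(T_1)\le C_0$.

The proof occupies Sections 3–7, where we assume $\mathcal E(T_1)\le K$. We use three conventions.

* Constants $C$ do **not** depend on $K$.
* $O(\varepsilon^\theta)$ denotes a quantity bounded by $C(K)\varepsilon^\theta$.
* $o(1)$ denotes a quantity that tends to $0$ with $\varepsilon$ for fixed $K$, uniformly in the data, in $T_1$ and in $t\le T_1$.

**Interpolation.** The bound $\mathcal E\le K$ gives
$$
\begin{aligned}
&\varepsilon\big(\|q\|_\infty+\|\nabla q\|_3\big)\le C\varepsilon\|q\|_{H^1}^{1/2}\|q\|_{H^2}^{1/2}=O(\varepsilon^{1/2}),\\
&\|u\|_{H^1}\le C\|u\|^{1/2}\|u\|_{H^2}^{1/2}=O(\varepsilon^{-1/2}),\\
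&\varepsilon\big(\|u\|_\infty+\|\nabla u\|_3\big)\le C\varepsilon\|u\|_{H^1}^{1/2}\|u\|_{H^2}^{1/2}=O(\varepsilon^{1/4}),\\
&\varepsilon\|\nabla u\|_4\le C\varepsilon\|u\|_{H^1}^{1/4}\|u\|_{H^2}^{3/4}=O(\varepsilon^{1/8}),\\
&\varepsilon\|u\|_{W^{2,4}}\le C\varepsilon\|u\|_{H^1}^{1/8}\|u\|_{H^3}^{7/8}\le C\varepsilon^{1/8}\mathcal D .
\end{aligned} \tag{3.2}
$$
In particular $\rho,\alpha\in[\frac12,2]$ for small $\varepsilon$. For smooth $F$,
$$
\|(F(\varepsilon q)-F(0))g\|_{H^j}\le O(\varepsilon^{1/2})\|g\|_{H^j}\qquad(j=0,1). \tag{3.3}
$$
Using also $\|\nabla u\|_4^2\le C\|u\|_4\|u\|_{W^{2,4}}$, we get
$$
\varepsilon\|u\cdot\nabla u\|=O(\varepsilon^{1/8}),\qquad \varepsilon\|u\cdot\nabla u\|_{H^1}\le O(\varepsilon^{1/8})\mathcal D. \tag{3.4}
$$
Since $\rho-1$ has mean zero, Poincaré's inequality gives $\|q\|\le C\|\nabla q\|$.

**Residuals.** Define $r=(r_1,r_2)$ by
$$
\begin{aligned}
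r_1&=a+\operatorname{div}u=(1-\alpha)a-\varepsilon\alpha\,u\cdot\nabla q,\\
r_2&=b+\nabla q=(1-\rho)b-\varepsilon\rho\,u\cdot\nabla u+\varepsilon Lu .
\end{aligned}
$$
By (3.2)–(3.4), $\|r\|=O(1)$ and $\|r\|\le O(\varepsilon^{1/8})\mathcal D$. Interpolating in time, and estimating $r_1$ directly, we obtain
$$
\|r_1\|_{L^\infty_tL^2}=O(\varepsilon^{1/4}),\qquad \|(r,\varepsilon u\cdot\nabla u)\|_{L^2_tL^2\cap L^4_tL^2}=o(1). \tag{3.5}
$$

**Two bounds independent of $K$.** We claim that
$$
\int_0^{T_1}\|u\|_{H^1}^2\,dt\le C,\qquad \int_0^{T_1}\|W\|^2\,dt\le C. \tag{3.6}
$$
The first is the energy identity for $\int\frac12\rho|u|^2+\varepsilon^{-2}H(\rho)$, where $H''=P'/\rho$ and $H(1)=H'(1)=0$. The bound for $a=r_1-\operatorname{div}u$ follows from it. Since $b=r_2-\nabla q$ vanishes on $\partial\Omega$,
$$
\|b\|^2=\langle b,r_2\rangle+\varepsilon\tfrac{d}{dt}\langle\operatorname{div}u,q\rangle-\langle\operatorname{div}u,a\rangle .
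$$
The time integral of the right side is at most $C+o(1)$. This proves (3.6).

## 4. The solenoidal part

**Lemma 5.** $\ \sup_{t\le T_1}\|w-v\|_4=O(\varepsilon^{1/8})$.

*Proof.* Divide the momentum equation by $\rho$ and test it with a divergence-free $\varphi\in H^2\cap H^1_0$. The terms $\rho^{-1}\nabla P(\rho)$ and $z\cdot\nabla z$ are gradients and drop out. We get
$$
\langle w_t,\varphi\rangle=\mu\langle w,\Delta\varphi\rangle+\mu\langle z,\Delta\varphi\rangle+\langle w\otimes w,\nabla\varphi\rangle+B(w,z,\varphi)+R(\varphi), \tag{4.1}
$$
where
$$
B(w,z,\varphi)=\langle w,(\operatorname{div}z)\varphi+z\cdot\nabla\varphi\rangle-\langle w\cdot\nabla z,\varphi\rangle,\qquad R(\varphi)=\langle Lu,(\rho^{-1}-1)\varphi\rangle .
$$
Hölder's inequality, and one integration by parts together with (3.3), give
$$
|B(w,z,\varphi)|\le C\|w\|_4\|z\|_{H^1}\|\varphi\|_{H^1},\qquad |R(\varphi)|\le O(\varepsilon^{1/2})\|\nabla u\|\,\|\varphi\|_{H^1}. \tag{4.2}
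$$

Fix $t$ and a divergence-free $\varphi_0\in C_c^\infty(\Omega)$ with $\|\varphi_0\|_{4/3}\le1$. Take $\varphi(s)=e^{-(t-s)A}\varphi_0$, so that $\langle w,\varphi_s\rangle=-\mu\langle w,\Delta\varphi\rangle$. Integrate (4.1) and subtract the mild formulation for $v$:
$$
\langle (w-v)(t),\varphi_0\rangle=\int_0^t\Big[\langle w\otimes w-v\otimes v,\nabla\varphi\rangle+B(w-v,z,\varphi)+\Lambda(s)z+R(\varphi)\Big]ds. \tag{4.3}
$$
Here $\Lambda(s)g=\mu\langle g,\Delta\varphi(s)\rangle+B(v(s),g,\varphi(s))$ is a linear functional on $H^1$. By (2.2), (2.3) and (F4),
$$
\|\Lambda(s)\|\le Ck(t-s),\qquad \|\Lambda'(s)\|\le Ck(t-s)\Big(1+\frac1s+\frac1{t-s}\Big).
$$
The integral of $k$ over any interval of length $\varepsilon$ is at most $8\varepsilon^{1/8}$.

*The term $R$.* For $t-s<\varepsilon$ use $\|\nabla u\|=O(\varepsilon^{-1/2})$. For $t-s>\varepsilon$ use (3.6) and $\|k\|_{L^2(\varepsilon,\infty)}\le C\varepsilon^{-3/8}$. Both parts contribute $O(\varepsilon^{1/8})$.

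*The term $\Lambda z$.* Since $\|z\|_{H^1}=O(1)$, times within $\varepsilon$ of $0$ or $t$ contribute $O(\varepsilon^{1/8})$. If $t>2\varepsilon$, then on $[\varepsilon,t-\varepsilon]$ we insert
$$
z=-\varepsilon\,\partial_tGq+Gr_1. \tag{4.4}
$$
By (3.5), the term $Gr_1$ contributes $O(\varepsilon^{1/4})$. We integrate the other term by parts in time. Its contribution is at most
$$
O(\varepsilon)\Big(k(\varepsilon)+1+\int_\varepsilon^{t-\varepsilon}\min(s,t-s)^{-15/8}ds\Big)=O(\varepsilon^{1/8}).
$$

Let $e=\|w-v\|_4$ and $m=\|w\|_4+\|v\|_4+\|z\|_{H^1}$. Taking the supremum over $\varphi_0$ in (4.3) yields
$$
e(t)\le O(\varepsilon^{1/8})+C\int_0^tk(t-s)\,m(s)e(s)\,ds\le O(\varepsilon^{1/8})+C\Big(\int_0^tm^{10}e^{10}\Big)^{1/10}.
$$
The function $m$ is $O(1)$ in $L^\infty_t\cap L^2_t$, hence in $L^{10}_t$. Gronwall's lemma applied to $e^{10}$ finishes the proof. ∎

For small $\varepsilon$, Lemma 5 and (3.6) give
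$$
\|w\|_4\le M+1,\qquad \int_0^{T_1}\|w\|_4^8\,dt\le C. \tag{4.5}
$$

## 5. The time derivative controls the other norms

The next lemma is a stationary form of the Matsumura–Nishida estimate [MN]. Choose finitely many smooth vector fields $Z_i$ on $\overline\Omega$ that generate, over $C^\infty(\overline\Omega)$, the fields tangent to $\partial\Omega$. Put
$$
[f,g]=\langle\Delta f,\Delta g\rangle+\sum_{i,j}\langle Z_iZ_jf,Z_iZ_jg\rangle .
$$

**Lemma 6.** (a) For $g\in H^2$, $\ \|g\|_{H^2}^2\le C\big([g,g]+\|g\|_{H^1}^2\big)$.

(b) If $U\in H^3\cap H^1_0$, $p\in H^2$ and $-LU+\nabla p=f$, then
$$
c\big(\|U\|_{H^3}^2+\|\nabla p\|_{H^1}^2\big)\le[\operatorname{div}U,p]+C\big(\|f\|_{H^1}^2+\|U\|_{H^1}^2\big).
$$

*Proof.* (a) Localize with a partition of unity. Interior pieces are immediate. In boundary normal coordinates $(y,s)$, the Laplacian is $\partial_s^2$ plus second derivatives in $y$ plus first-order terms. So the right side controls $\partial_y^2g$ and $\partial_s^2g$.

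Extend $g$ to $s<0$ by $3g(y,-s)-2g(y,-2s)$. The extension lies in $H^2$ and obeys the same two bounds. On the whole space, $\|\partial_s\partial_{y_i}g\|^2=\langle\partial_s^2g,\partial_{y_i}^2g\rangle$, which controls the mixed derivatives.

(b) Let $X=\|U\|_{H^3}+\|\nabla p\|_{H^1}$ and $\ell=\|f\|_{H^1}+\|U\|_{H^2}$. We claim that, for $S=\Delta$ and for $S=Z_iZ_j$,
$$
\langle S\operatorname{div}U,Sp\rangle\ge c\|S\operatorname{div}U\|^2-CX\ell. \tag{5.1}
$$
For $S=\Delta$ this follows from $\Delta p=(2\mu+\lambda)\Delta\operatorname{div}U+\operatorname{div}f$.

For $S=Z_iZ_j$ we have $SU\in H^1_0$ and $-LSU+\nabla Sp=Sf+h$, where the commutator terms satisfy $\|h\|\le CX$. Test with $SU$ and use $\|Sf\|_{H^{-1}}\le C\|f\|_{H^1}$:
$$
\mu\|\nabla SU\|^2\le\langle\operatorname{div}SU,Sp\rangle+CX\ell .
$$
Since $\|\operatorname{div}SU-S\operatorname{div}U\|\le C\|U\|_{H^2}$, this gives (5.1).

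Now sum (5.1) over $S$, apply (a) to $\operatorname{div}U$, and use (2.1). The result is $cX^2\le[\operatorname{div}U,p]+C\ell^2$. To conclude, absorb $\|U\|_{H^2}^2\le C\|U\|_{H^1}X$ by Young's inequality. ∎

Applying $\varepsilon\partial_t$ to (3.1) gives
$$
\begin{aligned}
\alpha(a_t+u\cdot\nabla a)+\varepsilon^{-1}\operatorname{div}b&=-\alpha\,b\cdot\nabla q+(\alpha'/\alpha)\,a\operatorname{div}u,\\
\rho(b_t+u\cdot\nabla b)+\varepsilon^{-1}\nabla a-Lb&=-\rho\,b\cdot\nabla u-\rho\alpha\,a\,(b+\varepsilon u\cdot\nabla u),
\end{aligned} \tag{5.2}
$$
where $\alpha'$ is the derivative of $\alpha$ with respect to $\varepsilon q$. Define
$$
Y(t)=1+\|W(t)\|^2+\int_0^t\|\nabla b\|^2 .
$$

**Lemma 7.** For small $\varepsilon$, $\ N(t)^2+\int_0^t\mathcal D^2\le CY(t)$.

*Proof. Step 1: highest derivatives.* Let $U=\varepsilon u$. Then
$$-LU+\nabla q=f:=-\rho(b+\varepsilon u\cdot\nabla u).$$
By (3.3) and (3.4),
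$$
\|f\|\le C\|b\|+o(1),\qquad \|f\|_{H^1}\le C\|\nabla b\|+O(\varepsilon^{1/8})\mathcal D .
$$
The continuity equation reads
$$\varepsilon^2(q_t+u\cdot\nabla q)+\operatorname{div}U=\beta\operatorname{div}U,\qquad\beta=1-1/\alpha.$$
Apply each operator $S$ and pair with $Sq$. Since $u$ vanishes on $\partial\Omega$ and $W^{2,4}\subset W^{1,\infty}$,
$$
\frac{\varepsilon^2}2\frac d{dt}[q,q]+[\operatorname{div}U,q]\le C\varepsilon^2\|u\|_{W^{2,4}}\|q\|_{H^2}^2+C\|\beta\operatorname{div}U\|_{H^2}\|q\|_{H^2}.
$$
We have
$$\|\beta\operatorname{div}U\|_{H^2}\le C\|\beta\|_\infty\|U\|_{H^3}+C\|\beta\|_{H^2}\|U\|_{W^{2,4}},$$
with $\|\beta\|_\infty=O(\varepsilon^{1/2})$ and $\|\beta\|_{H^2}=O(1)$. By (3.2), the right side of the differential inequality is therefore at most $O(\varepsilon^{1/8})\mathcal D^2$. Lemma 6 and integration in time give
$$
\varepsilon^2\|q(t)\|_{H^2}^2+\int_0^t\big(\varepsilon^2\|u\|_{H^3}^2+\|q\|_{H^2}^2\big)\le CY(t). \tag{5.3}
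$$

*Step 2: the gradient of $a$.* The first equation of (5.2) and (3.2) give
$$\|\varepsilon a_t\|\le C\|\nabla b\|+O(\varepsilon^{1/4})\mathcal D.$$
Since $Ea=\varepsilon\partial_tEq$, integration by parts on $(0,t)\times\mathbb R^d$ yields
$$
\int_0^t\|\nabla Ea\|^2=-\varepsilon\Big[\langle\Delta Eq,Ea\rangle\Big]_0^t+\int_0^t\langle\Delta Eq,E(\varepsilon a_t)\rangle .
$$
By (5.3), the right side is at most $CY(t)$. Together with (3.6), this proves $\int_0^t\mathcal D^2\le CY(t)$.

*Step 3: bounds at time $t$.* We have $\|\operatorname{div}u\|\le\|a\|+o(1)$. By (4.5), $\|u\|_4\le C+C\|\operatorname{div}u\|$.

Write $U=U_1+U_2$, where $LU_1=\nabla q$ and $LU_2=-f$ with zero boundary values. By (F2), $\|U_1\|_{H^3}\le C\|q\|_{H^2}$ and $\|U_2\|_{H^2}\le C\|f\|$. Split $E\operatorname{div}U$ at frequency $1/\varepsilon$, and use the decomposition only for the high frequencies:
$$
\|\operatorname{div}U\|_{H^1}\le C\big(\varepsilon^{-1}\|\operatorname{div}U\|+\varepsilon\|U_1\|_{H^3}+\|U_2\|_{H^2}\big)\le CY(t)^{1/2}.
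$$
Finally, (2.1) with $j=0$ gives $\varepsilon\|u\|_{H^2}+\|\nabla q\|\le CY(t)^{1/2}$. ∎

## 6. Acoustic waves that do not slip behave two-dimensionally

The energy estimate for (5.2) contains the term $\int|W|^3$. For $d=2$ it is at most $C\|W\|^2\|W\|_{H^1}$, which suffices for a global bound. For $d=3$ this inequality is false. We show that it nevertheless holds on time average, up to a small error.

Let $d=3$, $I=(0,1)$ and $\mathcal H=L^2(I;H^1\times(H^1_0)^3)$. Let $\mathcal K\subset\mathcal H$ be the closed subspace of those $W=(a,b)$ that satisfy
$$
a_\tau+\operatorname{div}b=0,\qquad b_\tau+\nabla a=0,\qquad \mathbb Pb=0 .
$$
In Lemmas 8 and 9, $L^p$ means $L^p(I\times\Omega)$.

**Lemma 8.** For $W\in\mathcal K$, $\ \|W\|_{L^4}^2\le C\|W\|_{L^2}\|W\|_{\mathcal H}$.

*Proof. Step 1: the boundary values of $a$.* For $\theta\in C_c^\infty(I)$ we have
$$\nabla\int\theta a\,d\tau=\int\theta'b\,d\tau\in H^1_0.$$
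Hence, on each component $\Gamma$ of $\partial\Omega$, the trace of $a$ is a function $g_\Gamma(\tau)$ of time alone.

Let $\nu$ be a smooth extension of the outer normal. Since $\operatorname{curl}b=0$ and $b|_{\partial\Omega}=0$, we have the Rellich identity
$$
\frac d{d\tau}\int_\Omega a\,b\cdot\nu=\int_\Omega\Big(b\otimes b:\nabla\nu+\tfrac12(a^2-|b|^2)\operatorname{div}\nu\Big)-\frac12\int_{\partial\Omega}a^2 .
$$
The norm $\|W(\tau)\|$ is constant in $\tau$. Integrating the identity therefore gives $\|g_\Gamma\|_{L^2(I)}\le C\|W\|_{L^2}$. The same argument for time difference quotients gives $\|g_\Gamma'\|_{L^2(I)}\le C\|W_\tau\|_{L^2}\le C\|W\|_{\mathcal H}$. We extend $g_\Gamma$ to $\mathbb R$ so that
$$
\|g_\Gamma\|_{H^j(\mathbb R)}\le C\|W\|_{L^2(I;H^j)}\qquad(j=0,1). \tag{6.1}
$$

*Step 2: extension through the wall.* Outside $\Omega$ let $s=\operatorname{dist}(x,\Omega)$. Let $\chi(s)$ be a cutoff that equals $1$ near $s=0$ and is supported in a thin collar. In the collar of $\Gamma$ put $g_\pm=g_\Gamma(\tau\pm s)$, and define
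$$
\tilde a=\tfrac12\chi\,(g_-+g_+),\qquad \tilde b=\tfrac12\chi\,(g_--g_+)\nabla s .
$$
Set $\tilde W=(\tilde a,\tilde b)$ equal to $W$ in $\Omega$, and to zero beyond the collars.

The traces match on $\partial\Omega$, so $\tilde W\in L^2(I;H^1(\mathbb R^3))$. Also $\operatorname{curl}\tilde b=0$ in $\mathbb R^3$. A direct computation gives
$$\tilde a_\tau+\operatorname{div}\tilde b=F_1,\qquad\tilde b_\tau+\nabla\tilde a=F_2,$$
where $F=(F_1,F_2)$ vanishes outside the collars, and in the collars
$$
F_1=\tfrac12(\chi'+\chi\Delta s)(g_--g_+),\qquad F_2=\tfrac12\chi'(g_-+g_+)\nabla s .
$$
These expressions contain no derivative of $g_\Gamma$, and they vanish at $s=0$. By (6.1),
$$
\|(\tilde W,F)\|_{L^2(I;H^j(\mathbb R^3))}\le C\|W\|_{L^2(I;H^j(\Omega))}\qquad(j=0,1). \tag{6.2}
$$

*Step 3: Strichartz' inequality.* The function $\zeta=\tilde a+i|D|^{-1}\operatorname{div}\tilde b$ solves
$$\zeta_\tau-i|D|\zeta=F_1+i|D|^{-1}\operatorname{div}F_2.$$
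Since $\tilde b$ is curl-free, it is recovered from $\operatorname{Im}\zeta$ by Riesz transforms. Apply (F5) and Duhamel's formula from an initial time $\tau_0\in I$, and average over $\tau_0$:
$$
\|W\|_{L^4}\le C\|(\tilde W,F)\|_{L^2(I;\dot H^{1/2}(\mathbb R^3))}.
$$
The lemma follows from $\|h\|_{\dot H^{1/2}}^2\le\|h\|\,\|\nabla h\|$ and (6.2). ∎

Let $\Pi$ be the orthogonal projection of $\mathcal H$ onto $\mathcal K$.

**Lemma 9.** For every $\delta>0$ there is $C_\delta$ with the following property. If $W\in\mathcal H$ and $r=(r_1,r_2)\in L^2$ satisfy
$$
\partial_\tau(W-r)+(\operatorname{div}b,\nabla a)=0,\qquad \mathbb P(b-r_2)=0, \tag{6.3}
$$
then $\|W-\Pi W\|_{L^2}\le\delta\|W\|_{\mathcal H}+C_\delta\|r\|_{L^2}$.

*Proof.* Subtracting $\Pi W$ preserves (6.3) and does not increase the $\mathcal H$ norm. So we may assume $W\perp\mathcal K$. If the claim fails, there are $W^n\perp\mathcal K$ with $\|W^n\|_{\mathcal H}=1$, $\|W^n\|_{L^2}\ge\delta$ and $r^n\to0$ in $L^2$. By (6.3),
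$$
\|W^n(\cdot+h)-W^n\|_{L^2((0,1-h)\times\Omega)}\le Ch+2\|r^n\|_{L^2}.
$$
By the Kolmogorov–Riesz criterion, a subsequence converges strongly in $L^2$ and weakly in $\mathcal H$. Its limit is nonzero and lies in $\mathcal K\cap\mathcal K^\perp$, a contradiction. ∎

We now return to the solution, with $d=2$ or $3$.

**Lemma 10.**
$$\int_0^t\|W\|_3^3\le C\Big(\int_0^t\|W\|^4\Big)^{1/2}\Big(\int_0^t\|W\|_{H^1}^2\Big)^{1/2}+o(1).$$

*Proof.* For $d=2$ this follows from the planar inequality $\|W\|_3^3\le C\|W\|^2\|W\|_{H^1}$. Let $d=3$.

Since $\|W\|_{10/3}^{10/3}\le C\|W\|^{4/3}\|W\|_{H^1}^2$, we have $\|W\|_{L^{10/3}_{t,x}}=O(1)$. So a time interval of length at most $\varepsilon$ contributes $O(\varepsilon^{1/10})$ to the left side. We may therefore assume that $t$ is a multiple of $\varepsilon$.

Rescale each window $(j\varepsilon,(j+1)\varepsilon)$ to $I$. Then $W=\partial_\tau(q,u)$, and the residual $r$ of Section 3 satisfies (6.3). Define $W^\sharp=\Pi W$ on each window. Summing Lemma 9 in $\ell^2$ over the windows gives
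$$\|W-W^\sharp\|_{L^2_{t,x}}\le\delta K+C_\delta\|r\|_{L^2_{t,x}}\qquad\text{for every }\delta>0.$$
By (3.5), it follows that
$$
\|W-W^\sharp\|_{L^2_{t,x}}=o(1). \tag{6.4}
$$

At each point, either $|W|\le2|W^\sharp|$ or $|W|\le2|W-W^\sharp|$. Hence
$$
|W|^3\le4|W||W^\sharp|^2+\sqrt2\,|W|^{5/2}|W-W^\sharp|^{1/2}.
$$
The integral of the last term is at most $\sqrt2\,\|W\|_{L^{10/3}_{t,x}}^{5/2}\|W-W^\sharp\|_{L^2_{t,x}}^{1/2}=o(1)$.

On the $j$-th rescaled window put $x_j=\|W\|_{L^2}\le K$, $h_j=\|W\|_{\mathcal H}$ and $e_j=\|W-W^\sharp\|_{L^2}$. By Lemma 8,
$$
\int_0^t\!\!\int_\Omega|W||W^\sharp|^2\le C\sum_j\varepsilon\,x_j(x_j+e_j)h_j .
$$
By (6.4) and Cauchy–Schwarz, $\sum\varepsilon x_je_jh_j=o(1)$. For the remaining sum, use Cauchy–Schwarz together with $\sum\varepsilon x_j^4\le\int_0^t\|W\|^4$ and $\sum\varepsilon h_j^2=\int_0^t\|W\|_{H^1}^2$. ∎

## 7. Proofs of the existence results

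**Proof of Proposition 4.** Test (5.2) with $(a,b)$. The singular terms cancel because $b\in H^1_0$. We use
$$\rho_t+\operatorname{div}(\rho u)=0,\qquad \alpha_t+\operatorname{div}(\alpha u)=(\alpha-\alpha'/\alpha)\operatorname{div}u,$$
and substitute $(\operatorname{div}u,\nabla q)=r-W$. This gives
$$
\begin{aligned}
\frac12\frac d{dt}\int(\alpha a^2+\rho|b|^2)+\mu\|\nabla b\|^2
\le{}& C\int|W|^2\big(|W|+|\nabla z|+|r|+\varepsilon|u\cdot\nabla u|\big)\\
&+\Big|\int\rho\,(b\cdot\nabla w)\cdot b\Big| .
\end{aligned}
$$
After an integration by parts and (3.3), the last term is at most
$$
C\|w\|_4\|b\|_4\|\nabla b\|\le C\|w\|_4\|b\|^{1/4}\|\nabla b\|^{7/4}\le\tfrac\mu2\|\nabla b\|^2+C\|w\|_4^8\|b\|^2 .
$$
We have $\nabla z=\nabla G(r_1-a)$, and $\nabla G$ is bounded on $L^2$ and $L^3$. So the first term on the right is at most
$$
C\|W\|_3^3+C\|W\|_3\|W\|_6\big(\|r\|+\varepsilon\|u\cdot\nabla u\|\big).
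$$
Now $W=O(1)$ in $L^4_tL^3\cap L^2_tL^6$. By (3.5), the second summand has time integral $o(1)$.

Integrating in time and applying Lemmas 10 and 7, we find
$$
Y(t)\le C+C\int_0^t\|w\|_4^8\,Y+C\Big(\int_0^t\|W\|^4\Big)^{1/2}Y(t)^{1/2}.
$$
By Young's inequality,
$$
Y(t)\le C+C\int_0^t\big(\|w\|_4^8+\|W\|^2\big)\,Y .
$$
By (3.6) and (4.5), the integral of the coefficient is at most $C$, independently of $K$ and $T_1$. Gronwall's lemma gives $Y\le C$. Lemma 7 then gives $\mathcal E(T_1)\le C_0$. ∎

**Proof of Theorem 1.** Enlarge $C_0$ so that $\mathcal E(0)\le C_0$, and take $K=C_0+1$. The function $\mathcal E$ is continuous. By Proposition 4, it stays at most $C_0$ on $[0,\min(T,T_\varepsilon))$.

On this interval $\rho\in[\frac12,2]$, and $\|(\rho,u)\|_{H^2}$ is bounded for fixed $\varepsilon$. So $T_\varepsilon\ge T$ by (F1). The remaining estimates follow from (3.2), Lemma 5, and (4.4) with (3.5). ∎

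**Proof of Corollary 2.** In each case it suffices to bound $\|v\|_4$ and apply Theorem 1 with a larger $M$.

Statement 1 follows from the local theory (F4).

For statement 2, the energy equality gives a time $t_1\le T_0(M)$ with $\|\nabla v(t_1)\|\le C$. The classical two-dimensional enstrophy estimate then gives $\|v(t)\|_{H^1}\le C$ for all $t\ge t_1$.

For statement 3, (2.2) gives
$$\|v(t)\|_4\le C'\|v(0)\|_4+C'\sup_{s\le t}\|v(s)\|_4^2,\qquad C'=C'(\Omega,\mu).$$
So small solutions stay small.

For fixed data, $v$ is bounded in $L^4$ on $[0,T]$ for every $T<T^*$. If $T^*=\infty$, the energy equality gives a time at which $\|v\|_4\le\eta$, so $v$ is bounded in $L^4$ on $[0,\infty)$. ∎

## 8. Proof of Theorem 3

The Neumann eigenfunctions span a dense subspace of $H^1(\Omega)$, so their traces cannot all be locally constant. Choose $\psi$ with
$$-\Delta\psi=\omega^2\psi,\qquad \omega>0,\qquad \partial_n\psi=0,\qquad \nabla\psi|_{\partial\Omega}\not\equiv0.$$
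Take $\rho_0=1+\varepsilon\psi$ and $u_0=0$. Then $v=0$, and all the estimates above hold for all time.

**The first oscillation.** In the time $\tau=t/\varepsilon$,
$$q_\tau+\operatorname{div}z=r_1,\qquad z_\tau+\nabla q=\mathbb Qr_2.$$
The residual is bounded in $L^\infty_\tau L^2$. By (3.2)–(3.4) it tends to zero in $L^\infty_\tau H^{-1}$, hence weakly-$*$ in $L^\infty_\tau L^2$. The pair $(q,z)$ is bounded in $L^\infty_\tau H^1\cap W^{1,\infty}_\tau L^2$, and its initial value tends to $(\psi,0)$. By uniqueness for the linear acoustic system with $z\cdot n=0$,
$$
z(\varepsilon\tau)\rightharpoonup-\omega^{-1}\sin(\omega\tau)\nabla\psi\quad\text{in }L^2(0,\pi/\omega;H^1). \tag{8.1}
$$
Since $w\to0$ in $L^\infty_tL^4$, the velocity $u(\varepsilon\tau)$ has the same limit in the sense of distributions. That limit does not vanish on $\partial\Omega$. So no subsequence of $u$ is bounded in $L^\infty_tH^1_0$, which is the second assertion.

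**The lower bound.** Let $\delta=\sqrt\varepsilon$ and $s=\operatorname{dist}(x,\partial\Omega)$. Take $\theta\in C_c^\infty([0,1))$ with $\theta(y)=y^2/2$ near $0$. The field $\nabla\psi$ is tangent to $\partial\Omega$, so there is a smooth field $h$ with $\nabla s\times h=\nabla\psi$ on $\partial\Omega$. Put
$$\varphi=\operatorname{curl}\big(\delta\,\theta(s/\delta)\,h\big).$$
For $d=2$, use $\nabla^\perp$ and a scalar $h$.

Then $\varphi$ is divergence-free, is supported in $\{s\le\delta\}$, and satisfies $|\nabla^j\varphi|\le C\delta^{-j}$ for $j\le2$. On $\partial\Omega$ we have $\varphi=0$ and $\partial_n\varphi=-\delta^{-1}\nabla\psi$. In particular,
$$
\|\varphi\|_{4/3}+\varepsilon\|\Delta\varphi\|_{4/3}\le C\delta^{3/4},\qquad \|\varphi\|_{H^1}\le C\delta^{-1/2}.
$$

Integrate (4.1) with this $\varphi$ over $0<t<\varepsilon\pi/\omega$. By Green's formula and (8.1),
$$
\int_0^{\varepsilon\pi/\omega}\langle z,\Delta\varphi\rangle\,dt=\delta\Big(\frac2{\omega^2}\int_{\partial\Omega}|\nabla\psi|^2+o(1)\Big).
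$$
By (4.2) and (3.2), the last three terms of (4.1) contribute $O(\varepsilon\delta^{-1/2})=O(\delta^{3/2})$. The two terms $\langle w_t,\varphi\rangle$ and $\mu\langle w,\Delta\varphi\rangle$ contribute at most $C\delta^{3/4}\sup_t\|w\|_4$. Therefore
$$\sup_t\|w\|_4\ge c\,\delta^{1/4}=c\,\varepsilon^{1/8}.\qquad∎$$
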